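\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,fullpage,hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Zhat}{\widehat{\Z}}
\newcommand{\calO}{\mathcal O}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ns}{ns}
\DeclareMathOperator{\spc}{sp}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Serre's uniformity question and the number of prime factors of $c_4$}
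\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve without complex multiplication. We show that the primes $\ell$ for which the $\ell$-adic Galois representation of $E$ is not surjective are effectively bounded in terms of the \emph{number} of prime factors of $c_4$, and likewise of $c_6$. The bound does not depend on the size of these factors, on the height of $E$, or on its conductor. We also answer Serre's uniformity question for the curves $y^2=x^3+ax+b$ for which $\log b^2/\log|a|^3$ stays away from $1$.

Both results follow from a statement that holds over all number fields: a non-CM point of bounded degree on a Cartan modular curve of large level cannot be close to a given singular modulus at any one place. The proof applies the arithmetic Hodge index theorem to weighted isogeny orbits, with weights that resonate with the endomorphisms of the CM curve.
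\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $K$ with absolute Galois group $G_K$. The torsion points of $E$ give rise to representations
\[
\rho_{E,N}\colon G_K\to\GL_2(\Z/N\Z),\qquad
\rho_{E,\ell^\infty}\colon G_K\to\GL_2(\Z_\ell),\qquad
\rho_E\colon G_K\to\GL_2(\Zhat).
\]
Serre \cite{Ser72} proved that if $E$ has no complex multiplication (CM) then $\rho_{E,\ell^\infty}$ is surjective for all large $\ell$, and he asked whether the meaning of ``large'' can be made independent of $E$. For $K=\Q$ and $\ell>37$, the only remaining possibility for a nonsurjective mod $\ell$ image is that it lies in the normalizer $N_{\ns}(\ell)$ of a nonsplit Cartan subgroup \cite{Ser81,Maz78,BP11,BPR13}.

This possibility is also the main gap in the classification of $\ell$-adic images over $\Q$ by Rouse, Sutherland, and Zureick-Brown \cite{RSZB22}. They left open the modular curves $X_{\ns}^+(\ell)$ for $\ell\ge19$, along with six individual curves. Most of the six have since been treated: for level $27$ see \cite{BBHJM25}, for level $49$ see \cite{FL25,Ngu26,AZB26}, and for level $121$ see \cite{Jas26}. The infinite family remains open.

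The known general bounds for a nonsurjective prime grow with the size of $E$. For bounds in terms of the height see \cite{MW93,LF16,Fur24}, and for bounds in terms of the conductor see \cite{Kra95} and, under GRH, \cite{Ser81,MW24}. Uniform bounds are known for curves with additional structure, such as semistable curves \cite{Maz78} and curves with a rational isogeny \cite{Lem19}.

\subsection{Main Theorem}

We do not answer Serre's question in full. We prove a bound that depends on $E$ only through a count of primes. Write $\omega(a)$ for the number of distinct prime factors of a nonzero integer $a$.

\begin{theorem}\label{thm:main}
There is an effectively computable absolute constant $C$ with the following property. Let $E/\Q$ be a non-CM elliptic curve, let $c_4$ and $c_6$ be the usual invariants of an integral Weierstrass model of $E$, and put $n\coloneqq16+\min\{\omega(c_4),\omega(c_6)\}$. Then $\rho_{E,\ell^\infty}$ is surjective for every prime
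\[
\ell>\exp\bigl(C(\log n\,\log\log n)^2\bigr).
\]
\end{theorem}

The invariants $c_4$ and $c_6$ record the primes at which $j(E)$ is congruent to $0$ or to $1728$, and what matters is that these two numbers are \defi{singular moduli}, that is, $j$-invariants of CM elliptic curves. For a place $v$ of a number field $K$ and $\alpha\in K^\times$, put
\[
\lambda_v(\alpha)\coloneqq \frac{[K_v:\Q_v]}{[K:\Q]}\,\log^+\frac1{|\alpha|_v},
\]
so that $\sum_v\lambda_v(\alpha)$ is the absolute logarithmic height $h(\alpha)$. Theorem~\ref{thm:main} is a consequence of the following local statement, in which $N_{\spc}$ denotes the normalizer of a split Cartan subgroup.

\begin{theorem}\label{thm:local}
Let $j_0$ be a singular modulus. There are effectively computable constants $c,C>0$, depending only on $j_0$, with the following property. Let $K$ be a number field of degree $d$ containing $j_0$, let $E/K$ be a non-CM elliptic curve, and let $q\ge17$ be an odd prime power for which $\rho_{E,q}(G_K)$ is conjugate to a subgroup of $N_{\ns}(q)$ or $N_{\spc}(q)$. Then for every place $v$ of $K$,
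\[
\lambda_v\bigl(j(E)-j_0\bigr)\le C\sqrt d\,\exp\Bigl(-c\,\frac{\sqrt{\log q}}{\log\log q}\Bigr)\bigl(h(j(E))+1\bigr).
\]
\end{theorem}

Thus, as $q$ grows with $d$ fixed, each single place accounts for a vanishing fraction of the height of $j(E)-j_0$.

\subsection{Outline of proof}

The curve $E$ gives a point $P$ on a modular curve of level $2q$. Suppose that at some place $P$ is within distance $\exp(-\varepsilon h)$ of a CM point $z$, where $h=h(j(E))$, and regard $\varepsilon$ and $d$ as fixed. The proof has the following steps.
\begin{itemize}\setlength{\itemsep}{2pt}
\item We attach to each point a Green function supported on a small disc; see Section~\ref{sec:curves}. The Hodge index theorem then limits how close the points of any weighted finite set can be to each other; see Section~\ref{sec:hodge}.
\item The Galois orbit of $z$ has $O(q)$ points, while the whole fiber above $j_0$ has about $q^2$. Applied to $P$ and this orbit, the inequality gives $h\ll q\log q$. Isogeny estimates give $h\gg q$; see Section~\ref{sec:bookkeeping}. These bounds miss a contradiction by a factor of $\log q$.
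\item If $P$ is close to $z$, then each point isogenous to $P$ is close to a point isogenous to $z$; see Section~\ref{sec:isogenies}. For a positive proportion of primes $p$, two of the $p$-isogenies from $z$ are endomorphisms and lead back to the fiber above $j_0$. With suitable weights, each such $p$ improves the inequality by a factor $1+1/(2\sqrt p)$; see Section~\ref{sec:resonator}.
\item The product of these factors over $p\ll\log q$ exceeds every power of $\log q$, which gives the contradiction; see Section~\ref{sec:proofs}.
\end{itemize}

Playing an upper bound for the height against an isogeny estimate is the strategy of Bilu and Parent \cite{BP11}. They obtain the upper bound from Runge's method at the cusps. That is not available for $X_{\ns}^+(\ell)$, whose cusps form a single Galois orbit, and we use CM points instead. The use of the Hodge index theorem to keep points apart goes back to Mumford \cite{Mum65}; see \cite{Bom83} for its relation to Runge's method and \cite{Bos99} for Green functions supported on open sets. Our weights are modeled on the resonance method of Soundararajan \cite{Sou08}, which Mili\'cevi\'c \cite{Mil10} applied to values of Maass forms at CM points. Intersections of two CM divisors on $X_{\ns}^+(\ell)$ are studied in \cite{LSV26}.

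\subsection{Applications}

Over number fields, Theorem~\ref{thm:local} bounds the level of a Cartan structure uniformly in the degree.

\begin{corollary}\label{cor:degree}
In the setting of Theorem~\ref{thm:local}, let $s$ be the number of primes of $K$ at which $j(E)-j_0$ has positive valuation, and put $n\coloneqq d+s+15$. Then
\[
q\le\exp\bigl(C(\log n\,\log\log n)^2\bigr),
\]
where $C$ is effectively computable and depends only on $j_0$.
\end{corollary}

For example, if $j(E)$ is an algebraic unit then $q$ is bounded in terms of $d$ alone. Over $\Q$, the corollary answers Serre's question for the $j$-invariants in any finitely generated subgroup of $\Q^\times$. The next result covers two further classes of curves.

\begin{corollary}\label{cor:eps}
For every $\varepsilon>0$ there is an effectively computable $\ell_0(\varepsilon)$ such that $\rho_{E,\ell^\infty}$ is surjective for all $\ell>\ell_0(\varepsilon)$ and all non-CM $E/\Q$ that satisfy one of the following conditions:
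\begin{enumerate}[{\rm(i)}]
\item the numerator of $j(E)$ or of $j(E)-1728$ is divisible by a prime power that is at least $\exp(\varepsilon h(j(E)))$;
\item $E$ has a model $y^2=x^3+ax+b$ with $a,b\in\Z$ and
\[
\min\{|a|^3,b^2\}\le\max\{|a|^3,b^2\}^{1-\varepsilon}.
\]
\end{enumerate}
\end{corollary}

Zywina \cite[Theorem~1.3]{Zyw15} found an explicit finite set $\mathcal I$ of integers, with largest element $1536$, that has the following property. For each $B$, outside a finite set of $j$-invariants, every non-CM $E/\Q$ with $\rho_{E,\ell}$ surjective for all $\ell>B$ has $[\GL_2(\Zhat):\rho_E(G_\Q)]\in\mathcal I$. This immediately gives the following.

\begin{corollary}
Fix $s\ge0$ and $\varepsilon>0$. Consider the non-CM curves $E/\Q$ that satisfy $\min\{\omega(c_4),\omega(c_6)\}\le s$ or one of the conditions of Corollary~\ref{cor:eps}. Outside a finite set of $j$-invariants, all of them have $[\GL_2(\Zhat):\rho_E(G_\Q)]\in\mathcal I$.
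\end{corollary}

\section{The modular curves}\label{sec:curves}

\subsection{Notation}

Absolute values on a number field $K$ are normalized to extend the standard ones on $\Q$. We put $n_v\coloneqq[K_v:\Q_v]/[K:\Q]$ and write $\C_v$ for the completion of an algebraic closure of $K_v$. At finite places, analytic spaces are Berkovich spaces. All implied constants are effectively computable and depend at most on $j_0$.

Throughout, $q$ is a power of an odd prime $\ell$, and $H$ is $N_{\ns}(q)$ or $N_{\spc}(q)$. The group $H$ contains the scalars, has surjective determinant, and has index
\[
M\coloneqq[\GL_2(\Z/q\Z):H]=\tfrac12q^2(1\mp1/\ell)\ge q^2/3.
\]

\subsection{Level structures on the Legendre family}

For $t$ in $U\coloneqq\PP^1-\{0,1,\infty\}$, let $E_t$ be the curve $y^2=x(x-1)(x-t)$. Let $t\colon Y\to U$ be the finite \'etale cover of degree $M$ that parameterizes $H$-level structures on $E_t$, and let $X$ be the smooth compactification of $Y$. The curve $X$ is geometrically connected, since $\det H$ is surjective and $\Gamma(2)$ surjects onto $\SL_2(\Z/q\Z)$.

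A point of $Y(\Qbar)$ is an isomorphism class of elliptic curves $E$ equipped with a basis of $E[2]$ and an $H$-level structure. If $E/K$ has $\rho_{E,q}(G_K)\le H$, then over $K(E[2])$ it is a quadratic twist of some $E_t$. Since $-I\in H$, it determines a point of $Y(K(E[2]))$.

Let $x\in Y(\Qbar)$, and let $C$ be a cyclic subgroup of $E_{t(x)}$ of order prime to $2q$. We write $x/C\in Y(\Qbar)$ for the curve $E_{t(x)}/C$ with both level structures carried along the isogeny. This operation commutes with the Galois action.

\subsection{Discs and Green functions}

For $a\in U(\C_v)$ and an odd integer $N\ge3$, put
\[
\delta_v(a)\coloneqq\min\{|a|_v,|1-a|_v\},\qquad
\kappa_v(N)\coloneqq\begin{cases}N^{-2}&\text{if }v\mid 2N\text{ or }v\mid\infty,\\1&\text{otherwise.}\end{cases}
\]

\begin{lemma}\label{lem:split}
The cover of $U$ that parameterizes bases of $E_t[N]$ up to sign is trivial over the open disc $D=\{|t-a|_v<\kappa_v(N)\delta_v(a)\}$.
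\end{lemma}

\begin{proof}
For archimedean $v$ this holds because $D\subset U(\C)$ is simply connected.

Suppose that $v$ lies above a prime $p\mid2N$. The cover is Galois and is generated by the $x$-coordinates of the $N$-torsion points, so it suffices to show that these are analytic on $D$. They are the roots of the division polynomial, which has degree $e=(N^2-1)/2$ in $x$, constant leading coefficient, and distinct roots for $t\ne0,1$. A theorem of Dwork, Robba, Schmidt, and van der Poorten \cite[Theorem~4.4]{BB11} states that a power series root of a separable polynomial of degree $e$ has radius of convergence at least $\sigma/(ep^{1/(p-1)})$, where $\sigma$ is the distance from the center to the nearest other zero of the resultant of the polynomial and its derivative. Here $\sigma\ge\delta_v(a)$ and $ep^{1/(p-1)}<N^2$.

Now suppose that $v$ is finite and $v\nmid2N$. If $|a|_v=|1-a|_v=1$, then $D$ is a residue disc of $U$ over $\Z[1/2N]$, where the cover is finite \'etale. Otherwise $a$ lies in the punctured residue disc of a cusp. With the local parameter $s=t$, $1-t$, or $1/t$ at that cusp, we have $D=\{|s-s(a)|_v<|s(a)|_v\}$. By the theory of the Tate curve, adjoining $s^{1/N}$ trivializes the cover over the punctured disc, and $s^{1/N}$ is analytic on $D$ because $v\nmid N$.
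\end{proof}

\begin{definition}
For $x\in Y(\C_v)$ put $r_v(x)\coloneqq\kappa_v(q)\delta_v(t(x))$. By Lemma~\ref{lem:split}, there is an open disc $B_v(x)$ in $Y$ that contains $x$ and is mapped isomorphically by $t$ onto $\{|t-t(x)|_v<r_v(x)\}$. The \defi{Green function} of $x$ is the nonnegative function on $X^{\rm an}_{\C_v}$ given by
\[
g_{x,v}\coloneqq\begin{cases}\log\bigl(r_v(x)/|t-t(x)|_v\bigr)&\text{on }B_v(x),\\0&\text{elsewhere.}\end{cases}
\]
\end{definition}

\section{Bookkeeping}\label{sec:bookkeeping}

We collect here the remaining results that we take from the literature.

\begin{enumerate}[(1)]\setlength{\itemsep}{4pt}
\item\label{fact:images} Let $E/\Q$ be a non-CM elliptic curve and let $\ell>37$. If $\rho_{E,\ell^\infty}$ is not surjective, then neither is $\rho_{E,\ell}$ \cite[IV-23, Lemma~3]{Ser68}, and $\rho_{E,\ell}(G_\Q)$ is conjugate to a subgroup of $N_{\ns}(\ell)$ \cite{Ser81,Maz78,BPR13}.

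\item\label{fact:isogeny} Let $E$ be a non-CM elliptic curve over a number field $K$ of degree $d$, with $\rho_{E,q}(G_K)\le H$. Then
\[
q\ll d\,\bigl(h(j(E))+\log(dq)\bigr).
\]
This is a weak form of a theorem of Le Fourn \cite[Theorem~5.2]{LF16} for primes and of Furio \cite[Theorem~5.1]{Fur24} for prime powers. They use the stable Faltings height, which is at most $h(j(E))/12+O(1)$. In particular,
\begin{equation}\label{eq:lower}
h(j(E))\gg q/d\qquad\text{if $d\le q^{1/4}$ and $q$ is sufficiently large.}
\end{equation}

\item\label{fact:heights} An isogeny of degree $N$ changes $h(j)$ by at most $12\log N+O(1)$ \cite[Theorem~1.1]{Paz19}. Since $h(j(E_t))=6h(t)+O(1)$, this gives
\begin{equation}\label{eq:heights}
h(t(x/C))\le h(t(x))+2\log\#C+O(1).
\end{equation}

\item\label{fact:hodge} Integrable adelic line bundles on a smooth projective geometrically connected curve over $K$ have a symmetric intersection pairing, which we normalize by dividing by $[K:\Q]$. If $s$ is a nonzero rational section of $\overline L_2$, then by \cite{CLT09}
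\begin{equation}\label{eq:induction}
\overline L_1\cdot\overline L_2=h_{\overline L_1}(\operatorname{div}s)-\sum_vn_v\int\log\|s\|_v\;c_1(\overline L_1)_v.
\end{equation}
The Hodge index theorem of Faltings and Hriljac \cite{Fal84,Hri85} states that $\overline L\cdot\overline L\le0$ whenever $\deg L=0$; see \cite{YZ17} for the adelic version.
\end{enumerate}

\section{An inequality from the Hodge index theorem}\label{sec:hodge}

Because our Green functions are nonnegative and have small support, the following inequality requires no information about the bad fibers or the Arakelov metric of $X$.

\begin{proposition}\label{prop:hodge}
Let $K$ be a number field, let $x_1,\ldots,x_N\in Y(K)$ be distinct points, and put $h_i\coloneqq h(t(x_i))+\log2$. For all real numbers $w_1,\ldots,w_N\ge0$ we have
\[
\sum_{i\ne k}w_iw_k\sum_vn_v\,g_{x_i,v}(x_k)\;\le\;\sum_iw_i^2\,(h_i+6\log q)+\frac2M\Bigl(\sum_iw_i\Bigr)\Bigl(\sum_iw_ih_i\Bigr).
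\]
\end{proposition}

\begin{proof}
For $x\in Y(K)$, let $\hat x$ be the line bundle $\calO_X(x)$ with the metrics $\|1\|_v=\exp(-g_{x,v})$. For all but finitely many $v$, the disc $B_v(x)$ is the residue disc of $x$ and this is the metric given by a smooth model. For every $v$ the metric is continuous, and its curvature is a probability measure $\mu_{x,v}$ supported on the boundary of $B_v(x)$: the uniform measure on a circle if $v$ is archimedean, and a point mass otherwise. Thus $\hat x$ is a semipositive adelic line bundle. Let $\overline L$ be the pullback under $t$ of $\calO(1)$ with the metrics that define the Weil height. It has degree $M$, and $\overline L\cdot\overline L=0$.

We compute three intersection numbers using \eqref{eq:induction}. For $x\ne y$, the nonnegativity of $g_{y,v}$ gives
\begin{equation}\label{eq:cross}
\hat x\cdot\hat y=\sum_vn_v\Bigl(g_{x,v}(y)+\int g_{y,v}\,d\mu_{x,v}\Bigr)\ge\sum_vn_v\,g_{x,v}(y).
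\end{equation}

Put $a=t(x)$. The function $g_{x,v}$ vanishes on the support of $\mu_{x,v}$, and the generator $(t-a)^{-1}$ of $\calO_X(x)$ at $x$ has norm $1/r_v(x)$ there. Therefore $\hat x\cdot\hat x=\sum_vn_v\log r_v(x)$. The places above $2$, $\ell$, and $\infty$ give $\sum_vn_v\log\kappa_v(q)=-6\log q$, and the product formula for $a(1-a)$ then yields
\begin{equation}\label{eq:self}
\hat x\cdot\hat x=-6\log q-\sum_vn_v\log\max\{|a|_v,|1-a|_v\}\ge-6\log q-h(a)-\log2.
\end{equation}

The bundle $\overline L$ has a section with $-\log\|s\|_v=\log^+|t|_v$. Its divisor is supported on the cusps, where every $g_{x,v}$ vanishes. On the support of $\mu_{x,v}$ we have $|t|_v\le|a|_v$ if $v$ is finite and $|t|_v\le2|a|_v$ otherwise. Hence
\begin{equation}\label{eq:L}
\hat x\cdot\overline L=\sum_vn_v\int\log^+|t|_v\,d\mu_{x,v}\le h(a)+\log2.
\end{equation}

By continuity we may assume that the $w_i$ are rational. Put $\hat D=\sum_iw_i\hat x_i$ and $w=\sum_iw_i$. The class $\hat D-(w/M)\overline L$ has degree $0$, so the Hodge index theorem gives
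\[
\hat D\cdot\hat D\le\frac{2w}M\,\hat D\cdot\overline L.
\]
Expanding both sides and applying \eqref{eq:cross}, \eqref{eq:self}, and \eqref{eq:L} proves the proposition.
\end{proof}

\section{Isogenies preserve closeness}\label{sec:isogenies}

Fix $t_0\in U(\Qbar)$ with $j(E_{t_0})=j_0$.

\begin{lemma}\label{lem:close}
There is a constant $c_1$, depending only on $j_0$, with the following property. Let $m\le q$ be a positive integer prime to $2q$, let $P\in Y(\Qbar)$ be a non-CM point, and fix an embedding $\Qbar\subset\C_v$. Then there are a point $z\in Y(\Qbar)$ above $t_0$ and a bijection $C\mapsto C_0$ from the cyclic subgroups of $E_{t(P)}[m]$ to those of $E_{t_0}[m]$ such that $\#C_0=\#C$ and
\[
g_{z/C_0,v}(P/C)\ge\log^+\frac1{|t(P)-t_0|_v}-c_1\log q\qquad\text{for all }C.
\]
\end{lemma}

\begin{proof}
Let $D$ be the open disc about $t_0$ of radius $\rho\coloneqq(qm)^{-2}\delta_v(t_0)$. Since $t_0$ is fixed, $\rho\gg q^{-4}$ uniformly in $v$. If $t(P)\notin D$, then the right side of the inequality is negative for a suitable $c_1$, and any choices will do. So assume that $t(P)\in D$.

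By Lemma~\ref{lem:split} with $N=qm$, the level structure of $P$ and each subgroup $C$ extend uniquely over $D$. Let $z$ and $C_0$ be their values at $t_0$. Taking quotients gives analytic maps
\[
\sigma_C\colon D\to Y,\qquad\sigma_C(t(P))=P/C,\qquad\sigma_C(t_0)=z/C_0.
\]
Fix $C$, and put $f\coloneqq t\circ\sigma_C$ and $a\coloneqq f(t_0)$. The function $f$ is analytic on $D$ and omits the values $0$ and $1$. Writing $u\coloneqq|t-t_0|_v/\rho$, we claim that there is a number $A$ with $1\le A\ll m^3$ such that
\begin{equation}\label{eq:lipschitz}
|f(t)-a|_v\le A\,u\,\delta_v(a)\qquad\text{for }u<1/A.
\end{equation}

If $v$ is finite, the nowhere vanishing functions $f$ and $1-f$ have constant absolute value on $D$. Hence $|f-a|_v\le\delta_v(a)$ on $D$, and the Schwarz lemma gives \eqref{eq:lipschitz} with $A=1$.

If $v$ is archimedean, put $\Theta\coloneqq1+\bigl|\log|a|_v\bigr|+\bigl|\log|1-a|_v\bigr|$. Schottky's theorem states that a holomorphic function $\phi$ on the unit disc that omits $0$ and $1$ satisfies $\log^+|\phi|\ll1+\log^+|\phi(0)|$ on the disc of radius $1/2$. Applying it to $f^{\pm1}$ and $(1-f)^{\pm1}$ shows that $\log|f|_v$ and $\log|1-f|_v$ are $O(\Theta)$ for $u\le1/2$. By the Borel--Carath\'eodory inequality, the functions $\log(f/a)$ and $\log((1-f)/(1-a))$ are then $O(\Theta u)$ for $u\le1/4$. This gives \eqref{eq:lipschitz} with $A\ll\Theta$. The algebraic number $a=t(z/C_0)$ has degree $O(m^2)$, and by \eqref{eq:heights} it has height $O(1+\log m)$. Liouville's inequality now gives $\Theta\ll m^3$, which proves the claim.

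By \eqref{eq:lipschitz}, the function $f$ maps the disc $\{u<1/(Aq^2)\}$ into the open disc about $a$ of radius $q^{-2}\delta_v(a)\le r_v(z/C_0)$. The former disc is connected, so $\sigma_C$ maps it into $B_v(z/C_0)$, and on it we have
\[
g_{z/C_0,v}(\sigma_C(t))\ge\log\frac1{Aq^2u}.
\]
This inequality holds trivially on the rest of $D$. Evaluating it at $t=t(P)$ proves the lemma.
\end{proof}

\section{Weighted isogeny orbits}\label{sec:resonator}

Let $\calO\coloneqq\End(E_{t_0})$, an order in an imaginary quadratic field. Let $k$ be the number field generated by $\calO$ and by all the solutions of $j(E_t)=j_0$. Every endomorphism of $E_{t_0}$ is defined over $k$.

\begin{definition}
A prime $p\ge5$ is \defi{admissible} if it does not divide the discriminant of $\calO$ and $p=\pi\bar\pi$ for some $\pi\in1+2\calO$.
\end{definition}

If $f$ is the conductor of $\calO$, then all but finitely many of the primes that split completely in the ray class field of $\calO\otimes\Q$ of modulus $2f$ are admissible. By the effective Chebotarev theorem, there are $\gg L/\log L$ admissible primes up to $L$ once $L$ is sufficiently large.

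\begin{proposition}\label{prop:resonator}
Let $F\supseteq k$ be a number field, let $v$ be a place of $F$, and let $P\in Y(F)$ be a non-CM point. Let $m\le q$ be a product of distinct admissible primes other than $\ell$, and put
\[
\eta\coloneqq h(t(P))+\log q,\qquad G\coloneqq\prod_{p\mid m}\Bigl(1+\frac1{2\sqrt p}\Bigr).
\]
Then
\[
\lambda_v\bigl(t(P)-t_0\bigr)\ll\frac{\sqrt{\eta q\log q}}G+\frac{m^2}q\Bigl(\eta+\sqrt{\eta q\log q}\Bigr)+\log q.
\]
\end{proposition}

\begin{proof}
Extend $v$ to $\Qbar$, and let $z$ and $C\mapsto C_0$ be as in Lemma~\ref{lem:close}.

\smallskip
\noindent\emph{Step 1: the CM points.}
The module $E_{t_0}[q]$ is free of rank one over $\calO/q\calO$, so $G_k$ acts on it through $(\calO/q\calO)^\times$. Let $Z$ be the orbit of $z$ under this group. Then $Z$ is $G_k$-stable. Scalars act trivially on $H$-level structures, so
\[
\#Z\le q^2/\varphi(q)\le3q/2.
\]

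For each $p=\pi\bar\pi$ dividing $m$, exactly two of the $p+1$ subgroups of $E_{t_0}$ of order $p$ are $\calO$-stable, namely $\ker\pi$ and $\ker\bar\pi$. Call a cyclic subgroup of $E_{t_0}[m]$ \defi{descending} if none of its subgroups of prime order is $\calO$-stable. For $n\mid m$ there are $\varphi(n)$ descending subgroups of order $n$, and the quotient by any of them has endomorphism ring $\Z+n\calO$. The sets
\[
W_n\coloneqq\{z'/C' : z'\in Z,\ C'\text{ descending of order }n\}\qquad(n\mid m)
\]
are therefore pairwise disjoint and $G_k$-stable, and $\#W_n\le\tfrac32q\,\varphi(n)$.

Every cyclic subgroup of $E_{t_0}[m]$ has the form $C_0=\ker\alpha\oplus C'$, where $\alpha$ is a product of some of the elements $\pi,\bar\pi$, and $C'$ is descending of order prime to $\deg\alpha$. The endomorphism $\alpha$ lies in $1+2\calO$, so it acts trivially on $E_{t_0}[2]$, and it is a unit modulo $q$. Hence $z/\ker\alpha\in Z$. Since $\alpha(C')$ is descending, we obtain
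\begin{equation}\label{eq:lands}
z/C_0=(z/\ker\alpha)/\alpha(C')\in W_{\#C'}.
\end{equation}

\smallskip
\noindent\emph{Step 2: the weights.}
As $C$ ranges over the cyclic subgroups of $E_{t(P)}[m]$, the points $P/C$ are pairwise distinct and lie outside the sets $W_n$, because $P$ is not a CM point. Define
\[
a(P/C)\coloneqq(\#C)^{-1/2},\qquad b(y)\coloneqq n^{-1/2}\quad\text{for }y\in W_n.
\]
Both functions are $G_F$-invariant. Put $A\coloneqq\prod_{p\mid m}(2+1/p)$. Using $1+(p+1)/\sqrt p\le p$ for $p\ge5$, we find
\begin{equation}\label{eq:norms}
\sum a^2=A,\qquad\sum b^2\le\tfrac32qA,\qquad\sum a\le m,\qquad\sum b\le\tfrac32qm.
\end{equation}
By \eqref{eq:lands}, the correlation of the two weights is the Euler product
\[
S\coloneqq\sum_Ca(P/C)\,b(z/C_0)=\prod_{p\mid m}\Bigl(1+\frac2{\sqrt p}+\frac{p-1}p\Bigr).
\]
The three terms in each factor come from the trivial subgroup, the two $\calO$-stable subgroups of order $p$, and the $p-1$ descending ones. For $p\ge5$ we have $(2-2/\sqrt p)/(2+1/p)\ge1/2$, so
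\begin{equation}\label{eq:gain}
\frac SA=\prod_{p\mid m}\Bigl(1+\frac1{\sqrt p}\cdot\frac{2-2/\sqrt p}{2+1/p}\Bigr)\ge G.
\end{equation}

\smallskip
\noindent\emph{Step 3: the inequality.}
Let $F'/F$ be a finite Galois extension over which all these points are defined, and let $u>0$. We apply Proposition~\ref{prop:hodge} over $F'$, with weights $a$ on the points $P/C$ and weights $ub$ on the sets $W_n$.

All terms on the left side are nonnegative, so that side is at least
\[
u\sum_{v'\mid v}n_{v'}\sum_{x,y}a(x)\,b(y)\,g_{y,v'}(x).
\]
The inner sum does not depend on $v'$, since $a$ and $b$ are $G_F$-invariant, and $\sum_{v'\mid v}n_{v'}=n_v\le1$. We keep only the pairs $(x,y)=(P/C,z/C_0)$. By Lemma~\ref{lem:close}, the left side is then at least $uS(\lambda-c_1\log q)$, where $\lambda\coloneqq\lambda_v(t(P)-t_0)$.

On the right side, \eqref{eq:heights} shows that $h_i\ll\eta$ for the points $P/C$ and $h_i\ll\log q$ for the points of the $W_n$. Together with \eqref{eq:norms} and $M\ge q^2/3$, this gives
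\[
uS(\lambda-c_1\log q)\le O\Bigl(A\eta+u^2Aq\log q+\frac{m^2}{q^2}(1+uq)(\eta+uq\log q)\Bigr).
\]
Take $u=\sqrt{\eta/(q\log q)}$. Then $uq\ge1$, and the right side is
\[
O\Bigl(A\eta+u\,\frac{m^2}q\bigl(\eta+\sqrt{\eta q\log q}\bigr)\Bigr).
\]
Dividing by $uS$ and using \eqref{eq:gain} and $S\ge1$ proves the proposition.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

Put $R(q)\coloneqq\sqrt{\log q}/\log\log q$, and write $j=j(E)$ and $h=h(j)$.

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We always have $\lambda_v(j-j_0)\le h(j-j_0)\ll h+1$. Taking $c\le1/8$ and $C$ large, this proves the theorem when $q$ is bounded or $d>q^{1/4}$. So assume that $q$ is large and $d\le q^{1/4}$. By \eqref{eq:lower} we then have $h\gg q/d$.

Let $F$ be the compositum of $K(E[2])$ and $k$, so that $[F:K]\ll1$. Let $P\in Y(F)$ be a point determined by $E$, and put $t=t(P)$. We have
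\[
j-j_0=\frac{256\prod_{i=1}^6(t-t_i)}{t^2(t-1)^2},
\]
where $t_1,\ldots,t_6\in k$ are the solutions of $j(E_{t_i})=j_0$, listed with multiplicity. At every place $w$ of $F$ we have $|t^2(t-1)^2|_w\le4\max\{1,|t|_w\}^4$ and $\max\{1,|t|_w\}\ll\max\{1,|t-t_i|_w\}$. Hence $|j-j_0|_w\gg\prod_i\min\{1,|t-t_i|_w\}$, uniformly in $w$, and therefore
\begin{equation}\label{eq:jtot}
\lambda_v(j-j_0)\le\sum_{w\mid v}\sum_{i=1}^6\lambda_w(t-t_i)+O(1).
\end{equation}
The double sum has $O(1)$ terms.

Let $m$ be the product of the admissible primes $p\le\frac18\log q$ other than $\ell$. Then
\[
G\le m\le4^{(\log q)/8}\le q^{1/4},\qquad\log G\gg\sum_{p\mid m}p^{-1/2}\gg R(q).
\]
We apply Proposition~\ref{prop:resonator} to each term of \eqref{eq:jtot}. Since $h\gg q/d\ge q^{3/4}$, we have
\[
\eta\ll h,\qquad\sqrt{\eta q\log q}\ll h\sqrt{d\log q},\qquad\log q\ll hq^{-1/2}.
\]
It follows that
\[
\lambda_v(j-j_0)\ll h\sqrt{d\log q}\,\bigl(G^{-1}+q^{-1/2}\bigr)\ll h\sqrt d\;\frac{\sqrt{\log q}}G.
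\]
Finally, $\log\log q=o(R(q))$, so $\sqrt{\log q}/G\ll\exp(-cR(q))$ for a suitable $c>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
If $d>q^{1/4}$ then $q<n^4$ and we are done, so assume that $d\le q^{1/4}$ and that $q$ is large. By \eqref{eq:lower} the height $h$ is large, so $h(j-j_0)\ge(h+1)/2$. At most $d+s\le n$ places of $K$ have $\lambda_v(j-j_0)>0$. Summing the bound of Theorem~\ref{thm:local} over them gives
\[
\tfrac12\le C\,n^{3/2}\exp(-cR(q)).
\]
Thus $\sqrt{\log q}\ll\log n\,\log\log q$. This implies $\log\log q\ll\log\log n$, and hence $\log q\ll(\log n\,\log\log n)^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\ell>37$ be a prime for which $\rho_{E,\ell^\infty}$ is not surjective. By item~\eqref{fact:images} of Section~\ref{sec:bookkeeping}, Corollary~\ref{cor:degree} applies with $K=\Q$ and $q=\ell$. We have $j=c_4^3/\Delta$ and $j-1728=c_6^2/\Delta$ with $\Delta\in\Z$, and $c_4c_6\ne0$ because $E$ does not have CM. Thus $s\le\omega(c_4)$ for $j_0=0$, and $s\le\omega(c_6)$ for $j_0=1728$.
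\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eps}]
We may assume that $\varepsilon\le1$. Suppose that $\rho_{E,\ell^\infty}$ is not surjective and that $\ell$ is large in terms of $\varepsilon$. By \eqref{eq:lower}, the height $h$ is also large. By Theorem~\ref{thm:local}, we have $\lambda_v(j-j_0)<\varepsilon h/2$ for $j_0\in\{0,1728\}$ and every place $v$ of $\Q$. This rules out (i).

In case (ii), put $T\coloneqq\max\{|a|^3,b^2\}$. We have
\[
j=\frac{6912\,a^3}{4a^3+27b^2},\qquad j-1728=\frac{-46656\,b^2}{4a^3+27b^2},
\]
so $h\le\log T+O(1)$. In particular $T$ is large, and $|4a^3+27b^2|\ge4T-27T^{1-\varepsilon}\ge T$. One of $|j|$ and $|j-1728|$ is therefore $O(T^{-\varepsilon})$. For the corresponding $j_0$ we obtain $\lambda_\infty(j-j_0)\ge\varepsilon h-O(1)$, a contradiction.
\end{proof}

\section{Comments on the remaining cases}

Our results do not determine $X_{\ns}^+(\ell)(\Q)$ for any new prime $\ell$. They show that a sequence of counterexamples to Serre's uniformity would have to resemble a sequence of CM points in one respect: for each singular modulus $j_0$, all prime power factors of the numerator of the norm of $j-j_0$ would be at most $\exp(o(h(j)))$. For differences of two singular moduli, a much stronger smoothness property is a theorem of Gross and Zagier \cite{GZ85}. We do not know how to exclude such $j$.

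The argument does not apply with $j_0=\infty$, so it does not settle the case of integral $j$-invariants. The map $X\to\PP^1$ has ramification index $q$ at the cusps, and closeness of $j$ to $\infty$ is diluted by this factor on $X$. It also does not apply to Borel subgroups over number fields. In that case a Galois orbit of CM points can fill almost the whole fiber above $j_0$, and the last term of Proposition~\ref{prop:hodge} is no longer small.

\end{document}
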